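\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\qed}{\hfill$\square$\par}
\begin{document}
\title{Adjoint linear systems and the underlying differentiable structure of an algebraic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\addtocounter{section}{-1}

\section{Introduction}

Let $S$ be a smooth complex projective surface, and let $C_1,\dots,C_r$ be distinct irreducible curves on it, with arbitrary singularities and intersections. This paper shows that differential topology determines all the numbers
\[ h^0(S,\ mK_S+a_1C_1+\dots+a_rC_r),\qquad m\ge1,\quad 0\le a_i\le m. \tag{0.1} \]
For $r=0$ these are the plurigenera
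\[ h^0(S,mK_S). \tag{0.1$'$} \]
They also include the logarithmic plurigenera of open surfaces, the plurigenera of orbifolds, and those of log canonical surfaces.

\st{Main Theorem.} {\it Let $(S;C_i)$ and $(S';C'_i)$ be as above. Suppose that an orientation preserving diffeomorphism $S\to S'$ takes $[C_i]$ to $\pm[C_i']$ in $H_2(S',\Z)$ for each $i$. Then all the numbers $(0.1)$ are the same for $S$ and $S'$.}
\medskip

The diffeomorphism need not take curves to curves, and the signs may depend on $i$. The bound $a_i\le m$ is sharp. Indeed, blow up nine points of a smooth plane cubic $C$. Then $mK+(m+1)C\sim C$, and $h^0(C)$ is $1$ or $2$ according to the position of the points.

Tyurin [T] used Spin-polynomials to show that the plane and the Hirzebruch surfaces are not diffeomorphic to surfaces of general type. Van de Ven's conjecture, that the Kodaira dimension is a smooth invariant, was completed by Friedman and Qin [F-Q]. The smooth invariance of (0.1$'$) is due to Friedman and Morgan [F-M] and Brussee [B]. For pairs, the closest results known to me are the relative Kodaira dimension of Li and Zhang [L-Z], the symplectic results of McLean on affine varieties [M], and deformation invariance of log plurigenera in log smooth families (see [H-M-X]).

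As in [T], we study the increment of the canonical class under a diffeomorphism. Seiberg--Witten theory makes this increment effective. The new step is to add up $2m-1$ increments. Outside two degenerate cases, this expresses (0.1) through the largest index of a Dirac operator in a set defined by the smooth manifold (Theorem 3.1). The degenerate cases are treated in Section 4, using [F-M].

Several ingredients come from earlier work. Canonical classes on one $4$-manifold are compared by Li and Liu [L-L]. The use of their convex hull follows LeBrun [LB]. Lemma 2.1 is a form of the almost minimal model of Miyanishi and Tsunoda [M-T], and Lemma 3.1 is in the spirit of Sakai [S 1].

The applications are to open surfaces, to surfaces with quotient singularities, and to plane curves. Two neighbouring problems are not settled here: Hirzebruch's question whether a surface of general type can be {\it homeomorphic} to a quadric (see [Sz]), and the symplectic invariance of the Kodaira dimension in higher dimensions (see [Wu]).

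\section{$Spin^{\mathbb C}$-structures and canonical classes}

Let $M$ be the oriented $4$-manifold underlying $S$, let $\sigma$ be its signature, and put $K=K_S$. A divisor and its class in $H^2(M,\Q)$ are denoted by the same letter, and $\equiv$ means equality of classes. An effective divisor may be zero.

The Dirac operator of a $Spin^{\mathbb C}$-structure with first Chern class $c$ has index $\ind(c)=(c^2-\sigma)/8$. For a divisor $X$ on $S$, the Riemann--Roch theorem reads
\[ \chi(X)=\ind(2X-K). \tag{1.1} \]

We regard $S'$ as a second complex structure on $M$, and mark its data with a prime. Replacing $S'$ by its complex conjugate preserves the orientation and the numbers (0.1), and changes the sign of every divisor class.

If $b^+=1$, the cone $\{x^2>0\}\subset H^2(M,\mathbb R)$ has two components. Call {\it forward} the one containing the ample classes of $S$. After conjugation we assume that the ample classes of $S'$ are forward too.

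\st{Definition 1.1.} Let $\KK\subset H^2(M,\Q)$ be the set of canonical classes of all projective complex structures on $M$ which induce the given orientation and, if $b^+=1$, have forward ample classes.
\medskip

The set $\KK$ is the same for $S$ and $S'$. If $b^+>1$, then $\KK=-\KK$.

We use two basic facts about the Seiberg--Witten invariant of a K\"ahler surface ([W], [Ta], [O-T], [F-M]).
\begin{enumerate}
\item The invariant of the canonical $Spin^{\mathbb C}$-structure, whose first Chern class is $-K$, equals $\pm1$.
\item If the twist of this structure by $v\in H^2(M,\Z)$ has nonzero invariant, then $v$ is the class of an effective divisor.
\end{enumerate}
For $b^+=1$ the invariant is taken in the chamber given by a large multiple of the K\"ahler form. This chamber depends only on the forward cone.

\st{Lemma 1.1.} {\it For every $k\in\KK$ there is an effective integral divisor $V$ on $S$ with $2V\equiv K-k$. In particular, for every nef class $H$ on $S$,}
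\[ K\cdot H=\max_{k\in\KK}\ k\cdot H. \tag{1.2} \]

\st{Proof.} By the first fact, some $Spin^{\mathbb C}$-structure with first Chern class $-k$ has nonzero invariant. It is the twist of the canonical structure of $S$ by a class $v$ with $-k\equiv-K+2v$. Apply the second fact. \qed

\st{Lemma 1.2.} {\it Let $\pi:S\to S_0$ be a composition of blow-ups of points, and let $E_1,\dots,E_s$ be the total transforms of the exceptional curves. Then $K-2\sum_{j\in J}E_j\in\KK$ for every subset $J$.}

\st{Proof.} The manifold $M$ is the connected sum of $S_0$ and $s$ copies of $\overline{\mathbb{CP}}{}^2$, with generators $E_j$. The reflection in $E_j$ is induced by an orientation preserving diffeomorphism. Since $E_j^2<0$, it preserves the forward cone when $b^+=1$. Transport the complex structure by these diffeomorphisms. \qed

\section{The positive part}

In this section $\Delta=\sum b_iC_i$ has arbitrary nonnegative rational coefficients. Fix a canonical divisor $K$ and put $L=K+\Delta$.

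If $L$ is pseudoeffective, it has a Zariski decomposition $L=P+N$ into $\Q$-divisors. Here $P$ is nef, $N$ is effective with negative definite support, and $P$ is orthogonal to the components of $N$. Recall that
\[ H^0(\lfloor mP\rfloor)=H^0(X)=H^0(\lfloor mL\rfloor)\quad\text{if }\ \lfloor mP\rfloor\le X\le\lfloor mL\rfloor. \tag{2.1} \]
Subtract from $\Delta$ and $N$ their greatest common part. This gives
\[ P=K+\Delta^*-N^*,\qquad \Delta^*=\sum\delta_iC_i,\quad 0\le\delta_i\le b_i, \tag{2.2} \]
where $\Delta^*$ and $N^*$ are effective and have no common component.

\st{Lemma 2.1.} {\it There is a composition of blow-ups of points $\pi:S\to S_0$ whose exceptional locus is the support of $N^*$, and}
\[ N^*=\sum\lambda_jE_j,\qquad 0<\lambda_j\le1. \tag{2.3} \]
{\it We have $P=\pi^*(K_{S_0}+\pi_*\Delta^*)$. A curve $C_i$ with $\delta_i\ge1$ does not meet $N^*$.}

\st{Proof.} If $N^*\ne0$, it has a component $E$ with $N^*\cdot E<0$. Since $P\cdot E=0$ and $\Delta^*\cdot E\ge0$, we have $K\cdot E<0$. So $E$ is a $(-1)$-curve, and
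\[ \lambda:=-N^*\cdot E=1-\Delta^*\cdot E\in(0,1]. \]
In particular $E$ meets no curve with $\delta_i\ge1$.

Contract $E$. Then $P$ is the pull-back of its image, and $N^*$ is the pull-back of its image plus $\lambda E$. The images again satisfy (2.2), with the same properties. Induction completes the proof. \qed

\medskip
Let $\overline{\mathcal C}\subset NS(S)_{\mathbb R}$ be the closure of the component of $\{x^2>0\}$ containing the ample classes.

\st{Lemma 2.2.} {\it Suppose that $Q\in\overline{\mathcal C}$ and that $L-Q$ is the class of an effective $\Q$-divisor. Then $L$ is pseudoeffective and $0\le Q\cdot P\le P^2$. If $P^2=0$, then $Q\equiv tP$ with $0\le t\le1$.}

\st{Proof.} The class $Q$ is pseudoeffective, hence so is $L$. The inequalities follow because $P$ is nef and $L\cdot P=P^2$.

Adding a suitable effective combination of the components of $N$ to an ample class, we get a nef and big class $H$ with $H\cdot N=0$. Then $0\le Q\cdot H\le P\cdot H$. If $P\equiv0$, the Hodge index theorem gives $Q\equiv0$. If $P\not\equiv0$ and $P^2=0$, then $Q\cdot P=0$, so $Q\equiv tP$. Intersecting with $H$ gives $0\le t\le1$. \qed

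\st{Theorem 2.1.} {\it Let $\Delta'=\sum b_i'C_i'$ on $S'$ satisfy $b'_iC'_i\equiv\pm b_iC_i$ for each $i$. Then $L$ is pseudoeffective if and only if $L'$ is. In that case $P'\equiv\pm P$, with the plus sign if $b^+=1$.}

\st{Proof.} Suppose that $L'$ is pseudoeffective. By (2.3) and Lemma 1.2, the class $K'-N'^*$ is a rational convex combination of elements of $\KK$. By Lemma 1.1, $K-(K'-N'^*)$ is the class of an effective $\Q$-divisor on $S$. Each $b_iC_i-\delta_i'C_i'$ is numerically a nonnegative multiple of $C_i$. So $L-P'$ is the class of an effective $\Q$-divisor on $S$. If $b^+>1$, the same holds for $L+P'$, by conjugation.

In particular $P'\in NS(S)_\Q$. Since $P'^2\ge0$, one of the classes $\pm P'$ lies in $\overline{\mathcal C}$, and for $b^+=1$ the class $P'$ does. By Lemma 2.2, $L$ is pseudoeffective, $|P\cdot P'|\le P^2$, and
\[ P^2=0\ \Longrightarrow\ P'\equiv tP\ \text{ with }|t|\le1. \]
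The same statements hold with $S$ and $S'$ exchanged.

If one of $P^2$, $P'^2$ vanishes, it follows that $P'\equiv\pm P$. Otherwise $|P\cdot P'|\le\min(P^2,P'^2)$, while the Hodge index theorem gives $(P\cdot P')^2\ge P^2P'^2$. So equality holds throughout, and again $P'\equiv\pm P$. \qed

\medskip
From now on $C_i'\equiv\pm C_i$ and $b'_i=b_i$. When $L$ is pseudoeffective we arrange $P'\equiv P$, conjugating $S'$ if $b^+>1$ and this is necessary.

\st{Corollary 2.1.} {\it We have $K'\cdot P=K\cdot P$, and $\delta_i'=\delta_i$ for all $i$.}

\st{Proof.} The first statement follows from (1.2).

An effective divisor numerically equivalent to $N$ equals $N$, because $N$ has negative definite support. Hence $b_i-\delta_i$ is the largest $s\le b_i$ for which $L-sC_i$ is pseudoeffective with positive part of class $P$. Apply Theorem 2.1 to $\Delta-sC_i$. The sign causes no ambiguity, since a nonzero nef class is not the negative of a nef class. \qed

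\section{Plurigenera as indices}

Let $m\ge2$ and $b_i=a_i/m$ with $0<a_i\le m$, so that (0.1) is $h^0(mL)$. In this section $L$ is pseudoeffective and
\[ P^2\ \text{ and }\ K\cdot P\ \text{ are not both zero.} \tag{3.1} \]

Let $R$ be the sum of the curves $C_i$ with $\delta_i=1$. Let $R_0$ be the union of the connected components of $R$ on which $P$ is numerically trivial. Call such a component $Z$ {\it integral} if $m\delta_j\in\Z$ for every $C_j$ meeting $Z$, and let $e$ be the number of integral components. Put $a_i^\circ=a_i-1$ if $C_i\subset R_0$, and $a_i^\circ=a_i$ otherwise.

\st{Definition 3.1.} Let $\mathcal A$ be the set of classes
\[ c=k_1+\dots+k_{2m-1}+2\sum x_iC_i,\qquad k_\alpha\in\KK,\quad x_i\in\Z,\quad |x_i|\le a_i^\circ, \tag{3.2} \]
which satisfy $c\cdot P>K\cdot P$.

\st{Theorem 3.1.} {\it Under the assumption $(3.1)$,}
\[ h^0(mL)=e+\max_{c\in\mathcal A}\ \ind(c). \tag{3.3} \]

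The proof consists of three lemmas. First we perturb $(m-1)P$ to a nef and big divisor.

List the curves $C_i$ with $P\cdot C_i>0$. After them list the remaining curves of $R-R_0$, in such an order that each meets an earlier curve. If $\Gamma_1,\Gamma_2,\dots$ is the resulting list, put
\[ A=(m-1)P+\sum_l\varepsilon^l\,\Gamma_l \]
with $\varepsilon>0$ small and rational. Then $A$ is nef: on a curve $\Gamma_l$ with $P\cdot\Gamma_l=0$ its degree is at least $\varepsilon^{l-1}+\varepsilon^l\Gamma_l^2>0$.

Also $A\cdot P>0$. This is clear if $P^2>0$. If $P^2=0$, then $\Delta\cdot P=-K\cdot P\neq0$, so some $C_i$ has $P\cdot C_i>0$. Hence $A^2\ge(m-1)A\cdot P>0$, and $A$ is big.

Put $d_i=m$ if $\delta_i=1$, and $d_i=\lceil(m-1)\delta_i\rceil$ otherwise. Then $\lfloor m\delta_i\rfloor\le d_i\le a_i$. So the divisor
\[ D=K+\lceil(m-1)P\rceil+R=mK+\sum d_iC_i-\lfloor(m-1)N^*\rfloor \tag{3.4} \]
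lies between $\lfloor mP\rfloor$ and $mL$.

A curve with $P\cdot C_i>0$ has $\delta_i=b_i$. If moreover $b_i<1$, then $(m-1)b_i=a_i-b_i$ is not an integer, so the perturbation does not change its rounded-up coefficient. Therefore
\[ K+\lceil A\rceil=D-R_0. \tag{3.5} \]

\st{Lemma 3.1.} $h^0(mL)-e=h^0(mL-R_0)=\chi(K+\lceil A\rceil)$.

\st{Proof.} On a smooth projective surface, $H^i(K+\lceil A\rceil)=0$ for $i>0$ and every nef and big $\Q$-divisor $A$. No normal crossing assumption is needed [S 2].

By (2.1), the divisors $\lfloor mP\rfloor$, $D$ and $mL$ have the same sections. Their differences contain no component of $R_0$. Hence
\[ h^0(mL-R_0)=h^0(D-R_0)=\chi(K+\lceil A\rceil). \]
By vanishing, $H^0(D)$ maps onto $\bigoplus_Z H^0(Z,D|_Z)$, where $Z$ runs over the connected components of $R_0$. It remains to show that $Z$ contributes $1$ if it is integral and $0$ otherwise.

By Lemma 2.1, $Z$ is disjoint from $N^*$. So for each curve $C\subset Z$ we have
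\[ \lfloor mP\rfloor\cdot C=-\{m\Delta^*\}\cdot C\le0. \]
If $Z$ is not integral, one of these degrees is negative. As $Z$ is reduced and connected, all sections then vanish on $Z$, and its contribution is $0$.

If $Z$ is integral, then $\OO(D)$ agrees near $Z$ with $\OO(m(K+\Delta^*))$, and is numerically trivial on $Z$. Moreover
\[ \deg\omega_Z=-(\Delta^*-Z)\cdot Z\le0. \]
If this degree is negative, then $h^1(\OO_Z)=0$, so $\OO(D)|_Z$ is trivial. If it is zero, then $Z$ is disjoint from $\Delta^*-Z$ and $\OO(D)|_Z=\omega_Z^m$. In this case $\omega_Z$ is numerically trivial and has a nonzero section, so it is trivial. In both cases the contribution is $1$. \qed

\st{Lemma 3.2.} {\it For every $c\in\mathcal A$ we have $\ind(c)\le h^0(mL-R_0)$.}

\st{Proof.} Write $c$ as in (3.2). By Lemma 1.1 there are effective divisors $V_\alpha$ with $2V_\alpha\equiv K-k_\alpha$. Put
\[ X=mK-\sum_{\alpha=1}^{2m-1}V_\alpha+\sum x_iC_i. \]
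Then $X\le mL-R_0$ and $2X-K\equiv c$. Since $P$ is nef and
\[ (K-X)\cdot P=\tfrac12(K-c)\cdot P<0, \]
Serre duality gives $h^2(X)=0$. By (1.1),
\[ \ind(c)=\chi(X)\le h^0(X)\le h^0(mL-R_0). \]
\qed

\st{Lemma 3.2$'$.} {\it The class $c=K+2\lceil A\rceil$ belongs to $\mathcal A$.}

\st{Proof.} We have $c\cdot P-K\cdot P\ge2A\cdot P>0$.

Write $\lfloor(m-1)N^*\rfloor=\sum n_jE_j$. Let $\nu_j$ be the coefficient in $N^*$ of the prime divisor created by the $j$-th blow-up. By (2.3), $\nu_j=\lambda_j+\sum_l\nu_l$, where $l$ runs over the earlier exceptional curves through the $j$-th centre. There are at most two of these, and
\[ n_j=\lfloor(m-1)\nu_j\rfloor-\sum_l\lfloor(m-1)\nu_l\rfloor. \]
Hence $0\le n_j<(m-1)\lambda_j+2$, and so $0\le n_j\le m\le2m-1$.

For $1\le\alpha\le2m-1$ put
\[ k_\alpha=K-2\sum_{j:\ n_j\ge\alpha}E_j. \]
These classes lie in $\KK$ by Lemma 1.2. By (3.4) and (3.5), $c$ has the form (3.2), with $x_i=d_i-1$ on $R_0$ and $x_i=d_i$ elsewhere. \qed

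\st{Proof of Theorem 3.1.} By Lemmas 3.1 and 3.2, $\ind(c)\le h^0(mL)-e$ on $\mathcal A$. By (1.1) and Lemma 3.1, equality holds for the class of Lemma 3.2$'$. \qed

\st{Corollary 3.1.} {\it Under the assumption $(3.1)$, $h^0(S,mL)=h^0(S',mL')$.}

\st{Proof.} The numbers $e$ and $a_i^\circ$ depend only on the $\delta_i$, $|P\cdot C_i|$ and $|C_i\cdot C_j|$. So by Theorem 2.1 and Corollary 2.1, the right side of (3.3) is the same for both surfaces. \qed

\section{The degenerate cases}

We keep the notation of Section 3, but now $P^2=K\cdot P=0$. A quantity is called {\it determined} if it has the same value for $S$ and $S'$. We use two more published results.
\begin{enumerate}
\item If $\Delta$ has coefficients in $[0,1]$ and $K+\Delta$ is pseudoeffective, then $P$ is semiample. The singularities of $\Delta$ are arbitrary ([Fu]; see also [Fj]).
\item The ordinary plurigenera are determined ([F-M], [B]).
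\end{enumerate}

\st{Lemma 4.1.} {\it If $P\not\equiv0$, then $h^0(mL)$ is determined.}

\st{Proof.} {\it Step 1: a formula.} A multiple of $P$ defines a fibration $\psi:S\to B$ with general fibre $F$. Since $K\cdot P=\Delta\cdot P=0$, the fibration is elliptic and $\Delta$ is vertical.

Let $g$ be the genus of $B$, and put $\chi=\chi(\OO_S)$. Let $\bar S$ be the relatively minimal model and $\bar K$ the pull-back of $K_{\bar S}$. Write the fibre over $p$ as $m_pf_p$, where $m_p$ is its multiplicity. For $x\in\Q_{\ge0}^r$ put
\[ t_p(x)=\max\Big\{t:\ K_{S/\bar S}+\sum x_iC_i-tf_p\ \text{is effective}\Big\}, \]
and let $t_p=t_p(b)$. Each fibre of $\bar S$, divided by $m_p$, has a component of multiplicity one. So $0\le t_p\le1$.

By Kodaira's canonical bundle formula, $\psi_*\OO(mL)$ is a line bundle of degree
\[ m(2g-2+\chi)+\sum_p\Big\lfloor m\Big(1-\frac{1-t_p}{m_p}\Big)\Big\rfloor. \tag{4.1} \]
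Likewise $P\equiv\rho F$, where
\[ \rho=2g-2+\chi+\sum_p\Big(1-\frac{1-t_p}{m_p}\Big)>0. \tag{4.2} \]

For $g\ge1$ the degree (4.1) exceeds $2g-2$. This is clear unless $g=1$, $\chi=0$ and all $m_p=1$. In that case the fibres of $\bar S$ are smooth, so each positive $t_p$ equals some $b_i\ge1/m$. By (4.2) there is a positive $t_p$.

Thus $h^0(mL)$ depends only on $g$, $\chi$ and the collection of pairs $(m_p,t_p)\neq(1,0)$. The number $\chi$ is topological. The genus $g$ is determined, because
\[ \psi^*H^1(B,\Z)=\{\alpha\in H^1(M,\Z):\ \alpha\cup P=0\}. \tag{4.3} \]

\smallskip\noindent{\it Step 2: the fibres with $t_p>0$.} Apply Theorem 2.1 to $\sum x_iC_i+uF$ with $u$ large, choosing $u'$ so that $u'F'\equiv uF$. The positive part is
\[ \bar K+uF+\Phi(x),\qquad \Phi(x)=\sum_pt_p(x)f_p, \]
since the remainder is effective, vertical, and contains no whole fibre. So the class $\bar K$ and the function $\Phi$ are determined. All classes occurring here are multiples of $P$, so we can compare them.

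We have $t_p(x)>0$ exactly when the strict transforms of all components of the fibre of $\bar S$ over $p$ occur in $\sum x_iC_i$ with positive coefficient. Let $I_p$ be the set of their indices. The sets $I_p$ are the minimal supports of the vectors $x$ with $\Phi(x)\ne0$, so they are determined.

For small $x$ supported on $I_p$ we have $\Phi(x)=\min(x_i/\mu_i)\,f_p$, where the $\mu_i$ are the multiplicities in $f_p$. Some $\mu_i$ equals $1$. So $f_p$ is the largest value of $\Phi(x)/\min_{i\in I_p}x_i$ for such $x$. Finally, $t_pf_p$ is the amount by which $\Phi(b)$ drops when the entries in $I_p$ are set to zero.

Hence the pairs $(f_p,t_p)$ with $t_p>0$ are determined. Since $F\equiv m_pf_p$, it remains to determine the class $F$ and the collection of multiplicities.

\smallskip\noindent{\it Step 3: the class $F$ and the multiplicities.} Recall that
\[ \bar K\equiv\Big(2g-2+\chi+\sum(1-1/m_p)\Big)F. \tag{4.4} \]

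Suppose that $\bar K$ is a positive multiple of $P$. By (4.1) with $\Delta=0$, the ordinary plurigenera determine $\sum_p(n-\lceil n/m_p\rceil)$ for all large $n$. The successive differences count the $p$ with $m_p\nmid n$. So the multiplicities are determined, and (4.4) determines $F$.

Suppose that $\bar K\equiv0$. There are four cases [BHPV].
\begin{itemize}
\item If $g=1$, there are no multiple fibres. Up to sign, $F$ is the product of a basis of the lattice (4.3).
\item If $\chi=2$, then $\bar S$ is a K3 surface. There are no multiple fibres, and $F$ is primitive.
\item If $\chi=1$, then $\bar S$ is an Enriques surface. There are two double fibres, and $F$ is twice a primitive class modulo torsion.
\item If $g=\chi=0$, then $\bar S$ is bielliptic. The centre of $\pi_1(M)$ is $\pi_1(F)$. The quotient by the centre is the orbifold group of $B$, which determines the multiplicities. The intersection number of $F$ with the Albanese fibre is the index of the image of the centre in $H_1(M,\Z)/\text{torsion}$. This determines $F$.
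\end{itemize}

Suppose that $\bar K$ is a negative multiple of $P$. Then $g=0$ and $\chi\le1$.

If $\chi=1$, there is at most one multiple fibre. By (4.2), some $p$ has $m_p=1$ and $t_p>0$. So $F$ is the largest of the classes $f_p$ found in Step 2, and (4.4) gives the multiplicity.

If $\chi=0$, then $\bar S$ is geometrically ruled over an elliptic curve, and there are two possibilities [Su]. Either the multiplicities are $(d,d)$ with $d\ge1$ and $\bar K$ is divisible by $2$, or they are $(2,2,2)$ and $\bar K$ is primitive. The class $\bar K$ tells which occurs. In the second case $F\equiv-2\bar K$. In the first, (4.2) again gives a $p$ with $m_p=1$ and $t_p>0$. So $F$ is determined, and $\bar K\equiv-2F/d$ gives $d$. \qed

\medskip
We treat $m=1$ next, since it enters the last case.

\st{Lemma 4.2.} {\it For any sum $Y$ of distinct curves $C_i$, the number $h^0(K+Y)$ is determined.}

\st{Proof.} Serre duality and the sequence of $\OO(-Y)\subset\OO$ give
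\[ h^0(K+Y)=p_g+h^1(\OO_Y)-\operatorname{rank}\big(H^1(\OO_S)\to H^1(\OO_Y)\big). \tag{4.5} \]
The number $p_g$ is topological.

The kernel of the last map does not change if $Y$ is replaced by its normalization, since an abelian variety maps trivially to the affine part of $\operatorname{Pic}^0Y$. A real class $\alpha\in H^1(M)$ vanishes on the normalization of $C_i$ if and only if $\alpha\cup[C_i]=0$, by positivity of $\int_{C_i}\alpha\wedge J\alpha$ for the harmonic representative. So the rank is determined.

The number $h^1(\OO_Y)$ depends only on the numbers $|C_i\cdot C_j|$ and the arithmetic genera $p_a(C_i)$. Replacing the singular points of $C_i$ by their Milnor fibres gives a connected embedded symplectic surface of genus $p_a(C_i)$. Such a surface has minimal genus in its homology class [O-S]. Hence $p_a(C_i)=p_a(C_i')$. \qed

\st{Lemma 4.3.} {\it If $P\equiv0$, then $h^0(mL)$ is determined.}

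\st{Proof.} Take $\pi:S\to S_0$ from Lemma 2.1, and put $\Delta_0=\pi_*\Delta^*$ and $P_0=K_{S_0}+\Delta_0\equiv0$. By (2.1), $h^0(mL)=1$ if $m\Delta_0$ is integral and $mP_0\sim0$, and $h^0(mL)=0$ otherwise. Integrality is determined by Corollary 2.1, so assume it.

If $\Delta_0=0$, we get an ordinary plurigenus. Otherwise $S$ is birationally ruled. If $S$ is rational, then $mP_0\sim0$ automatically.

So let $S_0\to B$ be a ruling with $g(B)\ge1$. Then $mP_0$ is the pull-back of a degree zero line bundle $\eta$ on $B$. The fibre class $\ell$ is determined up to sign by the cup product on $H^1$. So the degrees $|C_i\cdot\ell|$ are determined. Let $\bar S$ be a geometrically ruled model dominated by $S_0$, and let $\bar\Delta$ be the image of $\Delta_0$. Then $P_0$ is the pull-back of $K_{\bar S}+\bar\Delta\equiv0$.

\smallskip\noindent{\it Case 1: some horizontal component $C$ has coefficient $1$.} Then
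\[ 0=P_0\cdot C\ge2p_a(C)-2\ge0. \]
So $C$ is a smooth elliptic curve disjoint from $\Delta_0-C$, and $\eta$ becomes trivial on $C$. If $C$ is a section, then $\eta$ is trivial.

Otherwise $C$ is a bisection. The same argument on $\bar S$ shows that $\bar\Delta$ is the smooth image of $C$, and hence $\Delta_0=C$. By (4.5), $h^0(K_{S_0}+C)=0$. So $K_{S_0}+C$ has order exactly two, and $mP_0\sim0$ if and only if $m$ is even.

\smallskip\noindent{\it Case 2: all horizontal coefficients are less than $1$.} A section $\Sigma\subset\bar S$ with $\Sigma^2<0$ would have $(K_{\bar S}+\bar\Delta)\cdot\Sigma>0$. So all curves on $\bar S$ are nef. As $\bar\Delta^2=8(1-g(B))\le0$, the curve $B$ is elliptic, and the components of $\bar\Delta$ are disjoint and have square zero. By adjunction they are smooth and \'etale over $B$. Any blow-up would create a negative coefficient in $\Delta_0$, so $S_0=\bar S$.

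The support of $\Delta_0$ meets a fibre in at least three points. After an \'etale base change it becomes a union of disjoint sections, which trivialize the bundle. Hence
\[ S_0=(T\times\PP^1)/G, \]
where $G$ is a finite group of translations of an elliptic curve $T$, acting faithfully on $\PP^1$. The divisor $\Delta_0$ comes from a $G$-invariant divisor $\Delta_1$ on $\PP^1$.

The group $G$ is cyclic or the Klein group, and as in Lemma 4.1 the divisibility of $K_{S_0}$ tells which. For small $s>0$ the positive part of $K+(1+s)\Delta^*$ is numerically $-s\,\pi^*K_{S_0}$. So this divisibility is determined by Theorem 2.1.

Now $mP_0\sim0$ if and only if $G$ acts trivially on the line $H^0(\PP^1,m(K_{\PP^1}+\Delta_1))$. An element with rotation $\zeta$ at a fixed point of coefficient $\delta$ acts on this line by $\zeta^{\pm m(1-\delta)}$.

If $G$ is cyclic, its order $d$ is the largest degree of a component of $\Delta_0$. The condition is $d\mid m(1-\delta)$, where $\delta$ is the coefficient of a component of degree one, or $0$ if there is none. If $G$ is the Klein group, the condition is that $m(1-\delta)$ be even for the coefficients $\delta$ of the three orbits of length two. These are the coefficients of the components of degree two, completed by zeros. Both conditions are determined. \qed

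\section{Applications}

We first assemble the proof of the theorem stated in the Introduction.

\st{Proof of the Main Theorem.} Discard the curves with $a_i=0$. For $m=1$ use Lemma 4.2. For $m\ge2$ put $b_i=a_i/m$. If $L$ is not pseudoeffective, neither is $L'$, by Theorem 2.1, and both numbers vanish. Otherwise Corollary 3.1, Lemma 4.1 or Lemma 4.3 applies. \qed

\st{Theorem 5.1.} {\it Under the hypothesis of the Main Theorem, let $\Delta=\sum b_iC_i$ and $\Delta'=\sum b_iC_i'$ with $b_i\in[0,1]\cap\Q$. Then}
\[ h^0(S,mK_S+\lfloor m\Delta\rfloor)=h^0(S',mK_{S'}+\lfloor m\Delta'\rfloor)\quad\text{for all }m\ge1. \]
{\it In particular the two pairs have the same Kodaira dimension and volume. If both curves have simple normal crossings, the open surfaces $S\setminus\bigcup C_i$ and $S'\setminus\bigcup C_i'$ have the same logarithmic plurigenera.}

\st{Proof.} Take $a_i=\lfloor mb_i\rfloor$. For the last statement take all $b_i=1$. \qed

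\medskip
The next result extends the conjectures of Van de Ven and of Friedman and Morgan to orbifolds.

\st{Theorem 5.2.} {\it Let $X$ and $X'$ be normal projective surfaces with quotient singularities which are diffeomorphic as oriented orbifolds. Then $h^0(X,mK_X)=h^0(X',mK_{X'})$ for all $m\ge1$. In particular $K_X$ and $K_{X'}$ have the same Kodaira dimension.}

\st{Proof.} Near a singular point the diffeomorphism lifts to a diffeomorphism of $\mathbb C^2$ conjugating the local groups $G,G'\subset U(2)$. After an equivariant isotopy it is linear and orthogonal. The two complex structures are then fixed points of $G$ on the sphere of positively oriented orthogonal complex structures.

If $G\not\subset SU(2)$, this action has just two fixed points, which are conjugate complex structures. If $G\subset SU(2)$, the other $SU(2)$ factor of $SO(4)$ commutes with $G$, is connected, and acts transitively on the sphere.

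So after an isotopy the diffeomorphism is holomorphic or antiholomorphic near each singular point. It therefore lifts to the minimal resolutions $S$ and $S'$, and matches their exceptional curves $C_i$ and $C_i'$. Quotient singularities are log canonical, so
\[ h^0(X,mK_X)=h^0\Big(S,\ mK_S+m\sum C_i\Big). \]
Apply the Main Theorem. \qed

\medskip
The last formula holds for every log canonical surface. So the plurigenera of such a surface depend only on the oriented smooth manifold underlying a resolution and the classes of the exceptional curves.

Finally, call two reduced plane curves {\it combinatorially equivalent} if they have embedded resolutions with the same pattern of infinitely near points, and their components correspond with the same degrees and the same multiplicities at these points. The complements of such curves can have different fundamental groups, as Zariski's sextics with six cusps show.

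\st{Theorem 5.3.} {\it The complements of combinatorially equivalent plane curves have the same logarithmic plurigenera and the same logarithmic Kodaira dimension.}

\st{Proof.} Both resolutions are connected sums of $\mathbb{CP}^2$ with the same number of copies of $\overline{\mathbb{CP}}{}^2$. So there is an orientation preserving diffeomorphism matching the class of a line and the classes $E_j$. By hypothesis it matches the classes of all components of the total transforms. Apply Theorem 5.1. \qed

\bigskip\noindent{\bf References}\medskip

\noindent[BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, {\it Compact complex surfaces}, 2nd ed., Springer, 2004.

\noindent[B] R. Brussee, The canonical class and the $C^\infty$ properties of K\"ahler surfaces, New York J. Math. 2 (1996), 103--146.

\noindent[F-M] R. Friedman, J. Morgan, Algebraic surfaces and Seiberg--Witten invariants, J. Algebraic Geom. 6 (1997), 445--479.

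\noindent[F-Q] R. Friedman, Z. Qin, On complex surfaces diffeomorphic to rational surfaces, Invent. Math. 120 (1995), 81--117.

\noindent[Fj] O. Fujino, Minimal model theory for log surfaces, Publ. RIMS 48 (2012), 339--371.

\noindent[Fu] T. Fujita, Fractionally logarithmic canonical rings of algebraic surfaces, J. Fac. Sci. Univ. Tokyo Sect. IA 30 (1984), 685--696.

\noindent[H-M-X] C. Hacon, J. McKernan, C. Xu, On the birational automorphisms of varieties of general type, Ann. of Math. 177 (2013), 1077--1111.

\noindent[LB] C. LeBrun, Four-manifolds, curvature bounds, and convex geometry, in Progr. Math. 271, Birkh\"auser, 2009.

\noindent[L-L] T.-J. Li, A.-K. Liu, Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$, J. Differential Geom. 58 (2001), 331--370.

\noindent[L-Z] T.-J. Li, W. Zhang, Additivity and relative Kodaira dimensions, in {\it Geometry and analysis}, No. 2, Adv. Lect. Math. 18, 2011.

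\noindent[M] M. McLean, Symplectic invariance of uniruled affine varieties and log Kodaira dimension, Duke Math. J. 163 (2014), 1929--1964.

\noindent[M-T] M. Miyanishi, S. Tsunoda, Non-complete algebraic surfaces with logarithmic Kodaira dimension $-\infty$ and with non-connected boundaries at infinity, Japan. J. Math. 10 (1984), 195--242.

\noindent[O-T] C. Okonek, A. Teleman, Seiberg--Witten invariants for manifolds with $b_+=1$ and the universal wall crossing formula, Internat. J. Math. 7 (1996), 811--832.

\noindent[O-S] P. Ozsv\'ath, Z. Szab\'o, The symplectic Thom conjecture, Ann. of Math. 151 (2000), 93--124.

\noindent[S 1] F. Sakai, Semi-stable curves on algebraic surfaces and logarithmic pluricanonical maps, Math. Ann. 254 (1980), 89--120.

\noindent[S 2] F. Sakai, Weil divisors on normal surfaces, Duke Math. J. 51 (1984), 877--887.

\noindent[Su] T. Suwa, On ruled surfaces of genus 1, J. Math. Soc. Japan 21 (1969), 291--311.

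\noindent[Sz] Z. Szab\'o, Three minimal surfaces with $p_g=0$ and $(K^2,|\pi_1|)=(8,875),(6,1),(5,1)$, arXiv:2612.39521.

\noindent[Ta] C. Taubes, The Seiberg--Witten invariants and symplectic forms, Math. Res. Lett. 1 (1994), 809--822.

\noindent[T] A. Tyurin, The simple method of distinguishing the underlying differentiable structures of algebraic surfaces, arXiv preprint, October 1992.

\noindent[W] E. Witten, Monopoles and four-manifolds, Math. Res. Lett. 1 (1994), 769--796.

\noindent[Wu] J. Wu, On the symplectic deformation invariance of Kodaira dimension for threefolds, arXiv:2611.37066.

\end{document}
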